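\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\vN}{\mathfrak{N}}
\newcommand{\DA}{\mathfrak{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Lip}{\mathsf{L}}
\newcommand{\Haus}{\mathsf{Haus}}
\newcommand{\CGE}{\mathrm{CGE}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
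\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{step}[theorem]{Step}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov compactness for quantum Ricci bounds]{Gromov's compactness theorem for Quantum Metric Spaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L89, 46L57, 58B34, 53C23.}

\begin{abstract}
We prove a noncommutative version of Gromov's compactness theorem for Ricci curvature. Curvature and dimension are bounded through the complete gradient estimate $\CGE(K,N)$ of Wirth and Zhang. The quantum spaces which satisfy this estimate and whose matricial radius is at most $D$ form a compact class for the Gromov-Hausdorff propinquity, and the eigenvalues of their Laplacians converge along suitable subsequences. For $K\geq 0$, the matricial radius is controlled by the ordinary diameter. With no bound on the diameter, and once a localized base state is chosen, these spaces are pinned proper quantum metric spaces in the sense of Latr\'emoli\`ere, and they form a sequentially compact class for a local form of Gromov-Hausdorff convergence. Their C*-algebras are always nuclear, and the compact ones have spectral dimension at most $N$. The main tool is a volume doubling theorem which involves neither points nor balls.
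\end{abstract}
\maketitle
\tableofcontents

The Gromov-Hausdorff distance owes its place in Riemannian geometry to Gromov's compactness theorem \cite{Gromov}. A sequence of complete pointed manifolds, of dimension at most $N$ and Ricci curvature at least $K$, has a subsequence which converges to a proper metric space. The curvature-dimension bound survives in the limit \cite{LV,Sturm} and, when the diameters are bounded, the eigenvalues of the Laplacians converge \cite{CC,GMS}.

Noncommutative metric geometry, founded by Connes \cite{Connes89} and Rieffel \cite{Rieffel98,Rieffel04}, now has the vocabulary in which to look for such a theorem. Latr\'emoli\`ere's propinquity \cite{Lat15,Lat17a} is a Gromov-Hausdorff distance between quantum compact metric spaces which remembers the C*-algebra. His recent article \cite{Lat25} introduces pinned proper quantum metric spaces, in which slowly varying cutoff elements take the place of large balls. That article is motivated by the question of whether the convergence theory of Riemannian geometry has a noncommutative counterpart. So far, limits have mostly been obtained one family at a time, with the limit known in advance. We show here that curvature bounds produce limits, as they do for manifolds.

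\medskip

Our notion of curvature comes from quantum optimal transport \cite{CM,Wirth}. The geometry is carried by a trace-symmetric quantum Markov semigroup $P_t=e^{-t\Delta}$, whose carr\'e du champ $\Gamma$ gives the Lipschitz seminorm $\Lip(a)=\max\{\|\Gamma(a)\|,\|\Gamma(a^\ast)\|\}^{1/2}$. The bounds ``$\mathrm{Ric}\geq K$ and $\dim\leq N$'' are expressed by the complete gradient estimate $\CGE(K,N)$ of Wirth and Zhang \cite{WZ} for the logarithmic mean. This is the quantum form of the entropic curvature-dimension condition of \cite{EKS}. It holds for closed manifolds with these bounds and for their Connes-Landi deformations. It holds, with constants independent of the deformation parameter, for quantum tori and fuzzy spheres.

Say that a space with a tracial state $\tau$ has \emph{radius at most $D$} when every matrix $y$ over the algebra satisfies $\|y-(\tau\otimes\id)(y)\|\leq D\,\Lip(y)$. Fix $K\in\R$, $N\in[1,\infty)$ and $D>0$.

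\begin{introtheorem}\label{thm-A}
Every sequence of $\CGE(K,N)$ spaces of radius at most $D$ has a subsequence which converges, for the Gromov-Hausdorff propinquity, to a $\CGE(K,N)$ space of radius at most $D$. Along this subsequence, the traces, the heat semigroups and each eigenvalue of the Laplacians converge as well. If $K\geq 0$, a space whose state space has diameter at most $D$ has radius at most $7ND$.
\end{introtheorem}

When the diameter is unbounded we need a base state, and it must not spread out along the sequence. We call a space \emph{$D$-pinned} when its base state lies under a $1$-Lipschitz bump of radius at most $D$ and of trace one; see Definition (\ref{pinned-def}). For a manifold with a base point one can always take $D=1$.

\begin{introtheorem}\label{thm-B}
Every $D$-pinned $\CGE(K,N)$ space is a pinned proper quantum metric space in the sense of \cite{Lat25}. Every sequence of such spaces has a subsequence which converges locally, together with its traces and heat semigroups, to a $D$-pinned $\CGE(K,N)$ space.
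\end{introtheorem}

Local convergence means that all the algebras sit in one C*-algebra, where the localized Lipschitz balls converge for the Hausdorff distance; see Definition (\ref{local-def}). Local limits are unique up to isometry. The curvature-dimension bound also constrains each single space.

\begin{introtheorem}\label{thm-C}
The C*-algebra of a $D$-pinned $\CGE(K,N)$ space is nuclear. If the radius is at most $D$, then $\Delta$ has compact resolvent and, for all $p>N$ and $\lambda\geq1$, it has at most $C\lambda^{p/2}$ eigenvalues in $[0,\lambda]$, where $C$ depends only on $K,N,D,p$.
\end{introtheorem}

\medskip

Let us compare with earlier work. The compactness theorems of Rieffel \cite{Rieffel04}, Kerr and Li \cite{KL} and Latr\'emoli\`ere \cite{Lat17b} are analogues of Gromov's criterion by covering numbers: they assume uniform finite dimensional approximation, which is what we have to prove. Li \cite{Li} proved a compactness theorem for the ergodic actions of one fixed compact group, or coamenable compact quantum group. Junge and Mei \cite{JM} built quantum metric spaces from semigroups with nonnegative Bakry-\'Emery curvature, taking heat kernel bounds and compactness of the resolvent as hypotheses. Wirth and Zhang \cite{WZ} deduced from their conditions, on matrix algebras, a Bonnet-Myers theorem, the concavity of entropy power and several functional inequalities. On graphs, volume doubling has been derived from curvature and bounded degree; see \cite{Munch,GHH}. We know of no earlier volume comparison or compactness theorem under noncommutative Ricci bounds.

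\medskip

Gromov's proof counts disjoint balls with the Bishop-Gromov inequality. We replace that inequality with Theorem (\ref{doubling-thm}): a Lipschitz positive contraction lies, up to $\varepsilon$, below an $\varepsilon$-Lipschitz one of comparable trace. This follows from a bound on entropy production and the minimax theorem, and it produces exactly the kind of cutoff elements required in \cite{Lat25}. We replace the counting of balls with a counting of dimensions. Given many Lipschitz elements $a_i$, we apply the doubling theorem to the matrix $[a_ia_j^\ast]$. The slowly varying matrix above it is nearly constant and has bounded trace, so it nearly has bounded rank. Hence most of the $a_i$ lie close to a space of bounded dimension. The limit space is then found inside an ultraproduct.

Two restrictions should be stated. For $K<0$, we do not know whether a bound on the ordinary diameter suffices in Theorem (\ref{thm-A}). Also, Theorem (\ref{thm-A}) gives convergence for the metametric of \cite{Lat25}, but we do not claim this in Theorem (\ref{thm-B}). The metametric depends on an additional choice of Abelian subalgebras, called topographies, on which our hypotheses say nothing.

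\section{Quantum Curvature-Dimension Spaces}

We recall the curvature-dimension condition, and then derive the properties of the associated Lipschitz seminorm.

\subsection{The Complete Gradient Estimate}

\begin{notation}
Throughout, $\vN$ is a von Neumann algebra with separable predual, and $\tau$ is a normal semifinite faithful trace on $\vN$. The operator norm is $\|\cdot\|$ and the norm of $L^p=L^p(\vN,\tau)$ is $\|\cdot\|_p$. A \emph{density} is a positive element of $L^1$ of trace $1$. The support projection of $x\geq0$ is $\supp x$. Inner products are linear in the second variable. We write $\tau_k=\tau\otimes\Tr$ on $\Mat_k(\vN)$, with $\Tr$ not normalized. Both $\vN$ and $\Mat_k$ are regarded as unital subalgebras of $\Mat_k(\vN)$.
\end{notation}

Let $P=(P_t)_{t\geq0}$ be a semigroup of normal unital completely positive maps of $\vN$, with $\tau(P_t(a)b)=\tau(aP_t(b))$ for $a,b\geq0$, whose extension to $L^2$ is strongly continuous. Write $P_t=e^{-t\Delta}$ on $L^2$, and set $\E(a,b)=\langle\Delta^{1/2}a,\Delta^{1/2}b\rangle$ and $\E(a)=\E(a,a)$. Then $P$ is trace preserving and strongly continuous on $L^1$, and $\DA\coloneqq\vN\cap\dom\E$ is a *-algebra and a core for $\E$ \cite{DL}.

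\begin{definition}
The triple $(\vN,\tau,P)$ is a \emph{quantum Dirichlet space} when it comes with a normal Hilbert $\vN$-bimodule $\Hil$, an antiunitary involution $J$ of $\Hil$ with $J(a\xi b)=b^\ast(J\xi)a^\ast$, and a linear map $\partial:\dom\E\to\Hil$, such that
\[
\|\partial a\|^2=\E(a),\qquad \partial(a^\ast)=J\partial a,\qquad \partial(ab)=a\,\partial b+(\partial a)b\quad\text{for }a,b\in\DA .
\]
The \emph{carr\'e du champ} $\Gamma(a)\in L^1$ is defined by $\tau(\Gamma(a)x)=\langle\partial a,(\partial a)x\rangle$ for $x\in\vN$.
\end{definition}

Such a calculus is constructed in \cite{CS}. Only its normality is a restriction \cite{Wirth}, and it is automatic in finite dimension. Each \emph{amplification} $(\Mat_k(\vN),\tau_k,P\otimes\id)$ is again a quantum Dirichlet space, and we keep the same symbols for its semigroup and calculus.

The map $\Gamma$ is positive and quadratic, hence convex. The Leibniz rule and the properties of $J$ give, for $a,b,x\in\DA$,
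\begin{equation}\label{polar-eq}
2\langle\partial a,(\partial b)x\rangle=\E(a,bx)+\E(ax^\ast,b)-\E(x^\ast,a^\ast b).
\end{equation}
Let $\mathsf{l}_b$ and $\mathsf{r}_b$ be the left and right actions of $b$ on $\Hil$. If $b\in\DA$ is self-adjoint and $f$ is $C^1$ with $f(0)=0$, then $f(b)\in\DA$ and
\begin{equation}\label{chain-eq}
\partial f(b)=f^{[1]}(\mathsf{l}_b,\mathsf{r}_b)\,\partial b,\qquad f^{[1]}(x,y)=\frac{f(x)-f(y)}{x-y}.
\end{equation}
This is the Leibniz rule when $f$ is a polynomial, and follows in general since $\E$ is closed.

\begin{notation}
Let $\Lambda(x,y)=\int_0^1x^\theta y^{1-\theta}\,d\theta$ be the logarithmic mean. For $\rho\in\vN$ positive and $\xi\in\Hil$, set $\|\xi\|_\rho^2=\langle\xi,\Lambda(\mathsf{l}_\rho,\mathsf{r}_\rho)\xi\rangle$. We also set
\[
\alpha(t)=2\int_0^te^{-2Ks}\,ds,\qquad \beta(t)=2\int_0^te^{2Ks}\,ds=e^{2Kt}\alpha(t),\qquad \omega(t)=\int_0^t\sqrt{\frac{N}{\beta(s)}}\,ds .
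\]
As $t\to0$ we have $\alpha(t)\sim\beta(t)\sim2t$ and $\omega(t)\sim\sqrt{2Nt}$.
\end{notation}

The next definition is that of \cite{WZ}, where it is stated in finite dimension. It does not change when $\tau$ is multiplied by a constant.

\begin{definition}
A \emph{$\CGE(K,N)$ space} is a quantum Dirichlet space such that, in every amplification,
\begin{equation}\label{CGE-eq}
\|\partial P_ta\|_\rho^2+\frac{\alpha(t)}{N}\,|\E(a,P_t\rho)|^2\leq e^{-2Kt}\,\|\partial a\|_{P_t\rho}^2
\end{equation}
for all $t>0$, all $a\in\dom\E$ and all bounded densities $\rho$.
\end{definition}

Amplifications of a $\CGE(K,N)$ space are $\CGE(K,N)$ spaces. We will use the dimension term through the inequality
\begin{equation}\label{dim-eq}
|\E(a,P_t\rho)|^2\leq\frac{N}{\beta(t)}\,\|\partial a\|^2_{P_t\rho}.
\end{equation}

\begin{remark}\label{closure-rmk}
A bounded sequence in $\vN$ which converges in $L^2$ converges for the strong* topology in every normal representation. Since $\Lambda$ is continuous, each term of \eqref{CGE-eq} converges when $a_i\to a$ in the form norm and $\rho_i\to\rho$ in $L^2$ with $\sup_i\|\rho_i\|<\infty$.
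\end{remark}

\subsection{The Lipschitz Seminorm}

Fix a $\CGE(K,N)$ space, and set $\Var_t(a)=P_t(a^\ast a)-P_t(a)^\ast P_t(a)$. We first extract the Bakry-\'Emery estimate from \eqref{CGE-eq}, together with its two usual consequences.

\begin{lemma}\label{BE-lemma}
If $a\in\DA$, then $\Gamma(P_ta)\leq e^{-2Kt}P_t\Gamma(a)$ and $\Var_t(a)\leq\alpha(t)P_t\Gamma(a)$. If $a\in\vN\cap L^2$, then $\beta(t)\Gamma(P_ta)\leq\Var_t(a)$.
\end{lemma}

\begin{proof}
Let $\rho$ and $\nu$ be bounded densities with $\supp\nu=1$. Without its dimension term, \eqref{CGE-eq} is homogeneous in the density. Applying it to $a\otimes e_{12}$ and $\mathrm{diag}(\varepsilon\nu,\rho)$, we get
\[
\langle\partial P_ta,\Lambda(\varepsilon\mathsf{l}_\nu,\mathsf{r}_\rho)\partial P_ta\rangle\leq e^{-2Kt}\langle\partial a,\Lambda(\varepsilon\mathsf{l}_{P_t\nu},\mathsf{r}_{P_t\rho})\partial a\rangle .
\]
As $\varepsilon\to0$, the function $\log(1/\varepsilon)\Lambda(\varepsilon x,y)$ tends to $y$ if $x>0$, and to $0$ if $x=0$. On $[0,c]^2$ it is at most $c\log(1/\varepsilon)\Lambda(\varepsilon,1)\leq c$. Bounded convergence gives $\tau(\Gamma(P_ta)\rho)\leq e^{-2Kt}\tau(\Gamma(a)P_t\rho)$, which is the first inequality.

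Let $a\in\vN\cap L^2$. By \eqref{polar-eq}, the derivative of $s\mapsto\tau(P_s(\rho)\,|P_{t-s}a|^2)$ on $(0,t)$ is $2\tau(P_s(\rho)\Gamma(P_{t-s}a))$. Therefore
\[
\tau(\rho\Var_t(a))=2\int_0^t\tau\big(\rho\,P_s\Gamma(P_{t-s}a)\big)\,ds .
\]
By the first inequality, $P_s\Gamma(P_{t-s}a)$ is at least $e^{2Ks}\Gamma(P_ta)$ and, if $a\in\DA$, at most $e^{-2K(t-s)}P_t\Gamma(a)$.
\end{proof}

We need the seminorm on elements which are not square integrable, so we define it through standard deviations, in the spirit of \cite{Rieffel14}.

\begin{definition}
For $a\in\vN$, set $\sigma_t(a)=\max\{\|\Var_t(a)\|,\|\Var_t(a^\ast)\|\}^{1/2}$ and
\[
\Lip(a)=\limsup_{t\to0}\frac{\sigma_t(a)}{\sqrt{2t}} .
\]
The element $a$ is \emph{Lipschitz} when $\Lip(a)<\infty$.
\end{definition}

Let $P_t=V^\ast\pi(\cdot)V$ be a normal Stinespring dilation and let $Q=VV^\ast$. Then $P_t(ab)-P_t(a)P_t(b)=V^\ast\pi(a)(1-Q)\pi(b)V$, so that
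\begin{equation}\label{comm-eq}
\sigma_t(a)=\|[Q,\pi(a)]\|\leq\|a\|,\qquad \|P_t(ab)-P_t(a)P_t(b)\|\leq\sigma_t(a)\|b\| .
\end{equation}

\begin{theorem}\label{lip-thm}
The following assertions hold for $a\in\vN$ and $t>0$.
\begin{enumerate}
\item $\Lip$ is a hermitian, Leibniz, weak* lower semicontinuous seminorm with $\Lip(1)=0$. If $a=a^\ast$, then $\Lip(e^{ia})\leq\Lip(a)$, and $\Lip(f(a))\leq c_f\Lip(a)$ for $f\in C_c^\infty(\R)$, where $c_f$ depends only on $f$.
\item $\sigma_t(a)\leq\sqrt{\alpha(t)}\,\Lip(a)$ and $\Lip(P_ta)\leq\sigma_t(a)/\sqrt{\beta(t)}$. In particular, $\Lip(P_ta)$ is at most $e^{-Kt}\Lip(a)$ and at most $\|a\|/\sqrt{\beta(t)}$.
\item If $a\in\DA$, then $\Lip(a)^2=\max\{\|\Gamma(a)\|,\|\Gamma(a^\ast)\|\}$.
\item $\|a-P_ta\|\leq\omega(t)\Lip(a)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each element of $\vN$ is the strong* limit of a bounded sequence in $\vN\cap L^2$, and $P_t$ is strong* continuous on bounded sets. Hence the inequality $\beta(t)\Var_s(P_ta)\leq\alpha(s)P_s\Var_t(a)$, given on $\vN\cap L^2$ by Lemma (\ref{BE-lemma}), holds on $\vN$. Thus
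\[
\frac{\sigma_s(P_ta)}{\sqrt{\alpha(s)}}\leq\frac{\sigma_t(a)}{\sqrt{\beta(t)}} .
\]
By \eqref{comm-eq}, $\sigma_s$ is weak* lower semicontinuous. Letting $t\to0$, and separately $s\to0$, proves (2). It follows that $\Lip=\sup_s\sigma_s/\sqrt{\alpha(s)}$ is a supremum of norms of commutators. This gives (1), the last part by Fourier inversion. Assertion (3) follows from Lemma (\ref{BE-lemma}), since $\Gamma(P_ta)\to\Gamma(a)$ in $L^1$ as $t\to0$.

For (4) we argue as in the Bonnet-Myers theorem of \cite{WZ}. Replacing $a$ with $a\otimes e_{12}+a^\ast\otimes e_{21}$, we may assume $a=a^\ast$. For self-adjoint $b\in\DA$ we have $\|\partial b\|_\nu^2\leq\tau(\nu\Gamma(b))$, because $\Lambda(x,y)\leq\frac{x+y}{2}$ and $J\partial b=\partial b$. If $a\in\vN\cap L^2$, apply \eqref{dim-eq} to $b=P_sa$ and integrate in time. With Lemma (\ref{BE-lemma}), we obtain for every bounded density $\rho$
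\[
|\tau(\rho(P_sa-P_{t+s}a))|\leq\int_0^t\left(\frac{N}{\beta(r)}\cdot\frac{\tau(P_r(\rho)\Var_s(a))}{\beta(s)}\right)^{1/2}dr .
\]
This extends to all self-adjoint $a\in\vN$ by dominated convergence. So $\|P_s(a-P_ta)\|\leq\omega(t)e^{-Ks}\Lip(a)$, and we let $s\to0$.
\end{proof}

\section{Quantum Volume Doubling}

In this section, $(\vN,\tau,P)$ is any $\CGE(K,N)$ space. We begin with a bound on the speed at which the heat flow flattens a density. It is an integrated bound on the Fisher information, related to the concavity of entropy power in \cite{WZ}.

\begin{lemma}\label{entropy-lemma}
Let $\rho$ be a density, and set $F_t(s)=\tau((P_t\rho-s)_+)$ for $s,t>0$. Then $F_t(s)$ is nonincreasing in $s$ and in $t$. There is $c_0\geq0$, depending only on $K$ and $N$, such that for $0<t\leq1$,
\[
\int_0^\infty\big(F_t(s)-F_1(s)\big)\frac{ds}{s}\leq\frac N2\log\frac1t+c_0 .
\]
\end{lemma}

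\begin{proof}
We have
\begin{equation}\label{excess-eq}
F_t(s)=\sup\{\tau(P_t(\rho)e)-s\tau(e): 0\leq e\leq1,\ \tau(e)<\infty\}.
\end{equation}
Since $P$ is symmetric and preserves positive contractions and the trace, this gives the monotonicity. It also shows that $F_t(s)$ is continuous in $\rho\in L^1$. By Fatou's lemma, we may therefore assume that $\rho$ is bounded.

Let $\delta>0$, $f(x)=\log(1+x/\delta)$ and $\nu=P_r\rho$. Then $f^{[1]}(x,y)=\Lambda(x+\delta,y+\delta)^{-1}$. Since $\Lambda$ is increasing, \eqref{chain-eq} gives $\|\partial f(\nu)\|_\nu^2\leq\E(f(\nu),\nu)$. So \eqref{dim-eq}, applied to $a=f(\nu)$, yields
\begin{equation}\label{fisher-eq}
\E(f(\nu),\nu)=\langle\partial\nu,\Lambda(\mathsf{l}_\nu+\delta,\mathsf{r}_\nu+\delta)^{-1}\partial\nu\rangle\leq\frac{N}{\beta(r)} .
\end{equation}
Let $\Phi(x)=\int_0^xf=\int_0^\infty(x-s)_+\frac{ds}{s+\delta}$. The function $\Phi$ is convex with Lipschitz derivative $f$, and $r\mapsto P_r\rho$ is $C^1$ in $L^2$ for $r>0$. Hence $\frac{d}{dr}\tau(\Phi(P_r\rho))=-\E(f(\nu),\nu)$, and
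\[
\int_0^\infty\big(F_t(s)-F_1(s)\big)\frac{ds}{s+\delta}=\tau(\Phi(P_t\rho))-\tau(\Phi(P_1\rho))\leq\int_t^1\frac{N}{\beta(r)}\,dr .
\]
Let $\delta\to0$, and take $c_0=\int_0^1|\frac{N}{\beta(r)}-\frac{N}{2r}|\,dr$.
\end{proof}

The minimax theorem turns this statement on states into an operator inequality.

\begin{lemma}\label{minimax-lemma}
For $\varepsilon\in(0,1)$ there is $C$, depending only on $K,N,\varepsilon$, with the following property. If $a$ is a positive contraction with $\tau(a)<\infty$ and $\Lip(a)\leq\ell$, where $\ell\geq1$, then there is a positive contraction $e$ such that
\[
P_1e\geq a-\varepsilon\quad\text{and}\quad\tau(e)\leq C\ell^C\tau(a).
\]
\end{lemma}

\begin{proof}
We may assume $a\neq0$. Let $c_1\geq1$ satisfy $\omega(t)\leq c_1\sqrt t$ on $[0,1]$, and let $t=(\varepsilon/2c_1\ell)^2$. Then $\|a-P_ta\|\leq\varepsilon/2$. Define $\kappa>1$ by
\[
\log\kappa=\frac2\varepsilon\left(\frac N2\log\frac1t+c_0\right),
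\]
so that $\kappa\leq C\ell^C$ for a suitable $C$. Let $v=\kappa\tau(a)$, and let $\mathscr{K}$ be the set of positive contractions of trace at most $v$. It is convex and weak* compact.

Let $\rho$ be a density and $s>0$. By Lemma (\ref{entropy-lemma}), there is $s'\in[s,\kappa s]$ with $F_t(s')\leq F_1(s')+\varepsilon/2$. By \eqref{excess-eq},
\[
\tau(\rho a)-\frac\varepsilon2\leq\tau(P_t(\rho)a)\leq s'\tau(a)+F_t(s')\leq sv+F_1(s)+\frac\varepsilon2 .
\]
There is $e\in\mathscr{K}$ with $\tau(P_1(\rho)e)\geq\inf_{s>0}(sv+F_1(s))$. Indeed, if $\supp P_1\rho$ has trace at most $v$, it will do. Otherwise, take $e=(1_{(s,\infty)}+\theta1_{\{s\}})(P_1\rho)$, with $s>0$ and $\theta\in[0,1]$ chosen so that $\tau(e)=v$. We have shown that
\[
\inf_\rho\max_{e\in\mathscr{K}}\tau(\rho(P_1e-a))\geq-\varepsilon .
\]
This function is affine in each variable and weak* continuous in $e$. By the minimax theorem \cite{Fan}, a single $e\in\mathscr{K}$ works for all densities $\rho$.
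\end{proof}

We come to our substitute for the Bishop-Gromov inequality. On a manifold, it says that a large neighborhood of a union of small balls has volume comparable to that of the union.

\begin{theorem}\label{doubling-thm}
For $\varepsilon\in(0,1)$ there is $C$, depending only on $K,N,\varepsilon$, with the following property. If $a$ is a positive contraction with $\tau(a)<\infty$ and $\Lip(a)\leq\ell$, where $\ell\geq1$, then there is a positive contraction $u$ such that
\[
u\geq a-\varepsilon,\qquad\Lip(u)\leq\varepsilon,\qquad\tau(u)\leq C\ell^C\tau(a).
\]
\end{theorem}

\begin{proof}
Choose an integer $m$ with $1/m\leq\varepsilon$ and $2/(m\beta(1))\leq\varepsilon^2$. Set $a_0=a$. For $i=0,\dots,m$, Lemma (\ref{minimax-lemma}) gives a positive contraction $e_i$ with
\[
u_i\coloneqq P_1e_i\geq a_i-m^{-2},\qquad\text{and we set}\qquad a_{i+1}\coloneqq 2u_i-u_i^2=1-(1-u_i)^2 .
\]
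Each $a_{i+1}$ is a positive contraction with $\tau(a_{i+1})\leq2\tau(e_i)$ and $\Lip(a_{i+1})\leq2/\sqrt{\beta(1)}$. So $\ell$ enters only at the first stage, and $\tau(u_i)\leq C\ell^C\tau(a)$ for all $i\leq m$, for a suitable $C$.

Let $u=\frac1m\sum_{i<m}u_i$. By construction,
\[
u_{i+1}-u_i\geq u_i-u_i^2-m^{-2}\geq-m^{-2}.
\]
Hence $u\geq a-1/m$. By Lemma (\ref{BE-lemma}), $\beta(1)\Gamma(u_i)\leq P_1(e_i^2)-u_i^2\leq u_i-u_i^2$. Since $\Gamma$ is convex,
\[
\beta(1)\Gamma(u)\leq\frac1m\sum_{i<m}\left(u_{i+1}-u_i+m^{-2}\right)\leq\frac2m .
\]
Thus $\Lip(u)\leq\varepsilon$ by Theorem (\ref{lip-thm}).
\end{proof}

\section{Pinned Spaces}

We now choose a base state, and prove that a neighborhood of it is uniformly finite dimensional at each scale.

\subsection{Uniform Local Compactness}

\begin{definition}
Let $\mu$ be a state of $\vN$, not necessarily normal, and let $\mu_k=\mu\otimes\id:\Mat_k(\vN)\to\Mat_k$. The \emph{radius} $\rad(x)\in[0,\infty]$ of $x\in\vN$ is the infimum of the real numbers $R\geq0$ such that
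\[
\|(y-\mu_k(y))x\|\leq R\,\Lip(y)
\]
for all $k\geq1$ and all Lipschitz $y\in\Mat_k(\vN)$.
\end{definition}

On a manifold with base point $x_0$, a function $f$ has radius at most $\sup_xd(x_0,x)|f(x)|$. The next definition is a uniform, matricial version of the boundedness axiom for pins in \cite{Lat25}. The normalization of the trace is modeled on the one used for pointed metric measure spaces.

\begin{definition}\label{pinned-def}
A \emph{$D$-pinned $\CGE(K,N)$ space} $(\vN,\tau,P,\mu,h)$ is a $\CGE(K,N)$ space on which $\Lip$ vanishes only at scalars, together with a state $\mu$ and a positive contraction $h$ such that
\[
\mu(h)=\tau(h)=1,\qquad\Lip(h)\leq1,\qquad\rad(\supp h)\leq D .
\]
Its \emph{C*-algebra} $\A$ is the norm closure of $\{a\in\vN:\Lip(a)+\rad(a)+\rad(a^\ast)<\infty\}$.
\end{definition}

\begin{convention}
From now on, constants may depend on $K$, $N$, $D$ and on the parameters named in each statement, but not on the space. In this section we work in a $D$-pinned $\CGE(K,N)$ space.
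\end{convention}

The radius is a seminorm, and
\begin{equation}\label{rad-eq}
\rad(xa)\leq\rad(x)\|a\|,\qquad\rad(P_tx)\leq\rad(x)+\big(\sqrt{\alpha(t)}+\omega(t)\big)\|x\| .
\end{equation}
For the second inequality, put $z=y-\mu_k(y)$ and compare $zP_t(x)$ first with $P_t(z)P_t(x)$, and then with $P_t(zx)$, using Theorem (\ref{lip-thm}) and \eqref{comm-eq}. In particular, $\A$ is a $P$-invariant C*-algebra. For a Lipschitz positive contraction $u\in\vN$ and $x$ of finite radius,
\begin{equation}\label{absorb-eq}
\|(1-u)x\|\leq(1-\mu(u))\|x\|+\Lip(u)\rad(x).
\end{equation}
Last, let $u\in\Mat_k(\vN)$ be positive and Lipschitz, and let $p\in\Mat_k$ be a projection. Then $\tau_k(u(h\otimes p))\leq\tau_k(u)$ and $|\tau_k((u-\mu_k(u))(h\otimes p))|\leq D\Lip(u)\Tr(p)$. Therefore
\begin{equation}\label{lower-eq}
\Tr(p\,\mu_k(u))\leq\tau_k(u)+D\,\Lip(u)\Tr(p).
\end{equation}

\begin{lemma}\label{norms-lemma}
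For $\varepsilon>0$ and $R\geq1$ there is $\delta>0$ such that, if $\|x\|$, $\Lip(x)$ and $\rad(x)$ are at most $R$ and $\|x\|_2\leq\delta$, then $\|x\|\leq\varepsilon$.
\end{lemma}

\begin{proof}
Dividing by $R$, we may assume $\|x\|\leq1$. Let $\eta\in(0,1)$. Theorem (\ref{doubling-thm}) gives a positive contraction $u\geq xx^\ast-\eta$ with $\Lip(u)\leq\eta$ and $\tau(u)\leq C\delta^2$, where $C$ depends on $\eta$ and $R$. By \eqref{lower-eq}, $\mu(u)\leq C\delta^2+D\eta$. Hence
\[
\|x\|^4=\|x^\ast(xx^\ast)x\|\leq\eta+\|ux\|\leq\eta+\mu(u)+R\eta\leq C\delta^2+(1+D+R)\eta .
\]
Choose $\eta$, and then $\delta$.
\end{proof}

The following lemma replaces the counting of balls. It uses the doubling theorem in amplifications of arbitrary size.

\begin{lemma}\label{rank-lemma}
For $\varepsilon>0$ and $R\geq1$ there is $C$ with the following property. Let $q$ be a projection with $\tau(q)\leq R$ and $\rad(q)\leq R$. Let $a_1,\dots,a_k\in q\vN q$ be contractions with $\Lip(a_i)\leq\ell$, where $\ell\geq1$. Then there is a subspace $Z\subseteq L^2$ with
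\[
\dim Z\leq C\ell^C\quad\text{and}\quad\frac1k\sum_{i=1}^k\dist_{L^2}(a_i,Z)^2\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
Choose an integer $m\geq\max\{2,4D\}$ with $2R(2+R)/m\leq\varepsilon$. Consider the column $v=k^{-1/2}\sum_ia_i\otimes e_{i1}\in\Mat_k(\vN)$. We have $\|v\|\leq1$ and, by \eqref{comm-eq}, $\Lip(v)\leq\ell$. So $y=vv^\ast$ is a positive contraction with $\Lip(y)\leq2\ell$ and $\tau_k(y)=\tau_k(v^\ast v)\leq R$.

Let $a=1-(1-y)^m$. Then $\Lip(a)\leq2m\ell$ and $\tau_k(a)\leq mR$. By Theorem (\ref{doubling-thm}), there is a positive contraction $u\in\Mat_k(\vN)$ with
\[
u\geq a-\frac1m,\qquad\Lip(u)\leq\frac1m,\qquad\tau_k(u)\leq C'\ell^{C'},
\]
where $C'$ does not depend on $k$. Let $p\in\Mat_k$ be the spectral projection of $\mu_k(u)$ for $[\frac12,1]$. By \eqref{lower-eq}, $\frac12\Tr(p)\leq\tau_k(u)+\frac14\Tr(p)$. Thus $p$ has rank at most $4C'\ell^{C'}$.

Since $\|v^\ast(1-y)^mv\|=\|y(1-y)^m\|\leq1/m$, we have $v^\ast(1-u)v\leq2/m$. Since $v=qv$, we have $\|(u-\mu_k(u))v\|\leq R/m$. As $1-p\leq2(1-\mu_k(u))$, it follows that
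\[
v^\ast(1-p)v\leq\frac{2(2+R)}{m}.
\]
The left hand side is supported under $q\otimes e_{11}$, so $\|v-pv\|_2^2\leq\varepsilon$. Let $Z$ be the span of the entries of the column $pv$. Its dimension is at most the rank of $p$.
\end{proof}

\begin{corollary}\label{covering-cor}
For $\varepsilon>0$ and $R\geq1$ there is $C$ such that, for every projection $q$ with $\tau(q)\leq R$ and $\rad(q)\leq R$, every $\varepsilon$-separated subset, for the operator norm, of $\{a\in q\vN q:\|a\|\leq1,\ \Lip(a)\leq R\}$ has at most $C$ elements.
\end{corollary}

\begin{proof}
Let $a_1,\dots,a_k$ be $\varepsilon$-separated. By Lemma (\ref{norms-lemma}), they are $\delta$-separated in $L^2$, with $\delta$ depending on $\varepsilon$ and $R$. Apply Lemma (\ref{rank-lemma}) with $\delta^2/32$ in place of $\varepsilon$. At least half of the $a_i$ lie within $\delta/4$ of $Z$. Their projections on $Z$ are $\delta/2$-separated and have length at most $\sqrt R$. As $\dim Z$ is bounded, so is $k$.
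\end{proof}

\subsection{Properness}

The cutoff elements of Theorem (\ref{doubling-thm}) have bounded trace. We now arrange for them to have bounded radius too.

\begin{theorem}\label{exhaustion-thm}
For each integer $j\geq1$ there are a constant $R_j$ and a positive contraction $g_j\in\A$ such that
\[
\Lip(g_j)\leq\frac1j,\qquad\mu(g_j)\geq1-\frac1j,\qquad\tau(\supp g_j)\leq R_j,\qquad\rad(\supp g_j)\leq R_j .
\]
\end{theorem}

\begin{proof}
We first localize Lemma (\ref{minimax-lemma}).

\begin{claim}
For $\varepsilon>0$ and $R\geq1$ there is $R'$ with the following property. If $a$ is a positive contraction and $\Lip(a)$, $\tau(a)$, $\rad(a)$ are at most $R$, then $P_1e\geq a-\varepsilon$ for some projection $e$ with $\tau(e)\leq R'$ and $\rad(e)\leq R'$.
\end{claim}

Let $\eta,\delta\in(0,1)$. Theorem (\ref{doubling-thm}), applied to $h$, gives a positive contraction $u$ with $\mu(u)\geq1-\eta$, $\Lip(u)\leq\eta$ and $\tau(u)\leq C_\eta$. By \eqref{absorb-eq} and Theorem (\ref{lip-thm}), $\|(1-P_1u)a\|\leq(1+R+\omega(1))\eta$.

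Set $w=P_1(a^2)$, $e=1_{[\delta,\infty)}(w)$ and $b=1-P_1e$. The projection $e$ is the product of $w$ with an element of norm at most $1/\delta$. So $\tau(e)$ and $\rad(e)$ are bounded in terms of $R$ and $\delta$, by \eqref{rad-eq}. Moreover,
\begin{align*}
\|ab\|_2^2\leq\tau(a^2b)=\tau(w(1-e))&\leq\delta\tau(u)+\tau(w(1-u))\\
&=\delta\tau(u)+\tau(a^2(1-P_1u))\leq\delta C_\eta+R(1+R+\omega(1))\eta .
\end{align*}
The norm, the seminorm and the radius of $ab$ are bounded independently of $\eta$ and $\delta$. By Lemma (\ref{norms-lemma}), we may choose $\eta$, and then $\delta$, so that $\|ab\|\leq\varepsilon/2$. Then $(a+b)^2\leq a+b+\varepsilon$, whence $a+b\leq1+\varepsilon$. This proves the claim.

Now run the construction in the proof of Theorem (\ref{doubling-thm}) from $a_0=h$, with the claim in place of Lemma (\ref{minimax-lemma}). By \eqref{rad-eq}, traces and radii are bounded by constants at each stage. We obtain a positive contraction $u\geq h-\varepsilon$ with $\Lip(u)\leq\varepsilon$, whose trace and radius are bounded in terms of $\varepsilon$.

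Fix $f\in C_c^\infty(\R)$ with values in $[0,1]$, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. Let $g=f(u)$. Then $\Lip(g)\leq c_f\varepsilon$, and $\mu(g)\geq1-2\varepsilon$ because $1-g\leq2(1-u)$. Also $\supp g\leq1_{[1/4,1]}(u)$, so its trace and radius are at most four times those of $u$. Choose $\varepsilon$ small in terms of $j$.
\end{proof}

By \eqref{absorb-eq}, we have
\begin{equation}\label{unit-eq}
\|(1-g_j)x\|\leq\frac{\|x\|+\rad(x)}{j}.
\end{equation}

We recall the definition from \cite[Section 1]{Lat25}. Let $\A$ be a separable C*-algebra with a state $\mu$. Let $\Lip$ be a hermitian, Leibniz, lower semicontinuous seminorm, finite on a dense *-subalgebra, whose kernel is $\C1$ if $\A$ is unital and $0$ otherwise. For $M\geq1$, write
\[
B_M(\A)=\{a\in\A:a=a^\ast,\ \Lip(a)\leq1,\ \|a\|\leq M\}.
\]
Then $(\A,\Lip,\mu)$ is a \emph{pinned proper quantum metric space} when:
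\begin{itemize}
\item[(a)] uniform convergence on $B_1(\A)$ induces the weak* topology on the state space; by \cite[Theorem 4.1]{Lat07}, this means that $h_0B_1(\A)h_0$ is totally bounded for some strictly positive $h_0$;
\item[(b)] for some state $\mu'$ and some strictly positive $h_0$ with $\mu'(h_0)=1$, the elements $h_0(a-\mu'(a))h_0$, for $a=a^\ast$ with $\Lip(a)\leq1$, form a bounded set;
\item[(c)] the states at finite Monge-Kantorovich distance from $\mu$ are weak* dense;
\item[(d)] there is an \emph{exhaustive sequence}, that is, a sequence of self-adjoint $g_j$ with $\Lip(g_j)\to0$, $\mu(g_j)\to1$ and $\|g_j\|\to1$.
\end{itemize}
It is shown there that, in such a space, $xB_M(\A)y$ is totally bounded for all $x,y\in\A$, and every exhaustive sequence is an approximate unit.

\begin{theorem}\label{proper-thm}
If $\A$ is the C*-algebra of a $D$-pinned $\CGE(K,N)$ space, then $(\A,\Lip,\mu)$ is a pinned proper quantum metric space, and $\A$ is weak* dense in $\vN$.
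\end{theorem}

\begin{proof}
By \eqref{unit-eq}, $(g_j)$ is an approximate unit of $\A$, and it gives (d). A weak* cluster point $z$ of $(g_j)$ has $\Lip(z)=0$ and $zh=h$, so $z=1$. Thus $g_j\to1$ strongly. Lipschitz elements are weak* dense in $\vN$, since they include all $P_ta$, and $g_jag_j\in\A$ when $a$ is Lipschitz. So $\A$ is weak* dense, and the kernel of $\Lip$ on $\A$ is as required.

By Corollary (\ref{covering-cor}), each $g_jB_M(\A)g_j$ is totally bounded. Hence $\A$ is separable and (a) holds. The element $\sum_j2^{-j}(1+R_j)^{-1}g_j$ is strictly positive and has finite radius, so a multiple of it gives (b) with $\mu'=\mu$. Last, any state $\varphi$ of $\A$ is the limit of the states $\varphi(g_j\cdot g_j)/\varphi(g_j^2)$, whose distance to $\mu$ is at most $R_j/\varphi(g_j^2)$. This is (c).
\end{proof}

\subsection{Nuclearity}

The dimension in Lemma (\ref{rank-lemma}) is polynomial in $\ell$. We use this to prove amenability, by adapting the entropy criterion of Avez \cite{Avez} for groups. The conclusion is akin to Connes' theorem that finite summability forces hyperfiniteness \cite{Connes89}.

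\begin{theorem}\label{nuclear-thm}
The C*-algebra $\A$ of a $D$-pinned $\CGE(K,N)$ space is nuclear.
\end{theorem}

\begin{proof}
Fix $j$, and write $g=g_j$ and $q=\supp g$. Let $\mathscr{W}$ be the set of unitaries $\exp(igag)$, with $a$ self-adjoint and Lipschitz. Each $w\in\mathscr{W}$ is Lipschitz and has $w-1\in q\vN q$, and the elements $wq$ generate $q\vN q$. We let them act on the left on $L^2(q\vN q)$.

Let $w_1=1,w_2,\dots,w_r\in\mathscr{W}$. Let $\Omega_0$ be the projection of $L^2(q\vN q)$ onto $\C q$, and set $\Omega_{m+1}=\frac1r\sum_iw_i\Omega_mw_i^\ast$. Then $\Omega_m$ is the average of the projections onto $\C Wq$, where $W$ runs over the $r^m$ words of length $m$ in the $w_i$. In particular, $\Tr(\Omega_mx)=\tau(x)/\tau(q)$ for $x\in q\vN q$.

Let $\varepsilon>0$. The contractions $(W-1)/2\in q\vN q$ have seminorm $O(m)$. By Lemma (\ref{rank-lemma}), $\Omega_m$ has mass at least $1-\varepsilon$ on a subspace whose dimension $d_m$ is bounded by a polynomial in $m$. So its $d_m$ largest eigenvalues add up to at least $1-\varepsilon$, while its rank is at most $r^m$. Its von Neumann entropy therefore satisfies
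\[
S(\Omega_m)\leq\log d_m+\varepsilon m\log r+\log2 .
\]
As $\varepsilon$ is arbitrary, $S(\Omega_m)=o(m)$. Now $S(\Omega_{m+1})-S(\Omega_m)$ is the average over $i$ of the relative entropy of $w_i\Omega_mw_i^\ast$ with respect to $\Omega_{m+1}$. By Pinsker's inequality, $w_i\Omega_mw_i^\ast-\Omega_{m+1}\to0$ in trace norm along a subsequence, for all $i$. Since $w_1=1$, the same holds for $w_i\Omega_mw_i^\ast-\Omega_m$.

By weak* compactness, there is a state $\varphi$ on $B(L^2(q\vN q))$ which extends $\tau/\tau(q)$ and is invariant under all of $\mathscr{W}$. The elements $x\in q\vN q$ with $\varphi(x\,\cdot)=\varphi(\cdot\,x)$ form a *-algebra. It is closed for $\|\cdot\|_2$ by the Cauchy-Schwarz inequality, so it is all of $q\vN q$. Thus $\varphi$ is a hypertrace, and $q\vN q$ is injective, hence semidiscrete \cite{Connes76,BO}. So there is a net of unital completely positive maps $\theta_\iota$ of $q\vN q$, factoring through matrix algebras, with $\theta_\iota(x)\to x$ weak* for all $x$. By the Schwarz inequality, $\|\theta_\iota(x)-x\|_2\to0$.

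For $t>0$, the map $P_t$ sends the unit ball of $q\vN q$ into a subset of $\A$ on which $\Lip$ and $\rad$ are bounded. By Lemma (\ref{norms-lemma}), $\|P_t\theta_\iota(x)-P_tx\|\to0$. Hence the completely positive contractions $a\mapsto P_t\theta_\iota(g_jag_j)$ of $\A$, which factor through matrix algebras, approximate the identity pointwise in norm: choose $j$, then $t$, then $\iota$.
\end{proof}

\section{The Compactness Theorem}

\subsection{Local Convergence}

Pointed metric spaces converge when they can be placed in one space so that their bounded parts converge for the Hausdorff distance. We use the dual statement. As in \cite{Lat25}, we localize by compressing on both sides.

\begin{definition}\label{local-def}
A sequence $(\A_n,\Lip,\mu_n)$ of pinned proper quantum metric spaces \emph{converges locally} to such a space $(\A,\Lip,\mu)$ when $\A$ and all the $\A_n$ can be embedded in a single C*-algebra so that:
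\begin{enumerate}
\item each Lipschitz $a\in\A$ is the norm limit of elements $a_n\in\A_n$ with $\limsup_n\Lip(a_n)\leq\Lip(a)$;
\item if $a_n\in\A_n$ converges to $a\in\A$, then $\mu_n(a_n)\to\mu(a)$ and $\Lip(a)\leq\liminf_n\Lip(a_n)$;
\item for all $x\in\A$ and all integers $M\geq1$,
\[
\lim_{n\to\infty}\Haus\big(x^\ast B_M(\A_n)x,\ x^\ast B_M(\A)x\big)=0 .
\]
\end{enumerate}
\end{definition}

\begin{theorem}
Two local limits of the same sequence are related by a *-isomorphism which preserves the seminorms and the pins.
\end{theorem}

\begin{proof}
Let $\U$ be a free ultrafilter and let $\B=\prod_\U\A_n$ be the norm ultraproduct. A local limit $\A$ embeds in $\B$, by sending $a$ to the class of any sequence converging to $a$. By (1) and (2), its pin is the restriction of $\mu=\lim_\U\mu_n$, and $\Lip(a)$ is the least value of $\lim_\U\Lip(a_n)$ over the representatives of $a$. So it suffices to show that two local limits $\A$ and $\A'$ have the same image in $\B$.

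If $y\in\B$ has a representative in $\prod_nB_M(\A_n)$ and $x\in\A$, then by (3), $x^\ast yx$ lies in the closure of the totally bounded set $x^\ast B_M(\A)x$. The same holds for $\A'$. Let $(g_j)$ and $(g'_j)$ be exhaustive sequences of contractions in $\A$ and $\A'$. By this observation and (1), there are self-adjoint contractions $f_j\in\A$ with $\Lip(f_j)\to0$ and $\|g_j(g'_j-f_j)g_j\|\to0$. Since $\mu(g_j)\to1$, we get $\mu(f_j)\to1$. So $(f_j)$ is exhaustive, and both $(f_j)$ and $(g_j)$ are approximate units of $\A$. Hence, for $x\in\A$, we have $x^\ast(1-g'_j)x\to0$, and so $g'_jx\to x$. If $x$ is self-adjoint and Lipschitz, then $g'_jxg'_j\in\A'$ by the same observation, and therefore $x\in\A'$. We conclude by density and symmetry.
\end{proof}

\subsection{Construction of the Limit}

Together with Theorem (\ref{proper-thm}), the next result is Theorem (\ref{thm-B}). We use the same symbols $P$, $\Delta$, $\E$, $\partial$, $\Lip$ and $\rad$ for all spaces.

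\begin{theorem}\label{main-thm}
Let $(\vN_n,\tau^n,P,\mu^n,h_n)_{n\in\N}$ be $D$-pinned $\CGE(K,N)$ spaces, with C*-algebras $\A_n$ and with cutoff elements $g_{j,n}$ given by Theorem (\ref{exhaustion-thm}). There are a subsequence, a $D$-pinned $\CGE(K,N)$ space $(\vN,\tau,P,\mu,h)$ with C*-algebra $\A$, and embeddings of $\A$ and the $\A_n$ in the Cuntz algebra $\mathcal{O}_2$, for which $(\A_n,\Lip,\mu^n)$ converges locally to $(\A,\Lip,\mu)$.

Moreover, $h_n\to h$ and $g_{j,n}\to g_j$, where $(g_j)$ is an approximate unit of $\A$. If $a_n\in\A_n$ converges to $a\in\A$, then for all $t$ and $j$,
\[
P_ta_n\to P_ta\qquad\text{and}\qquad\tau^n(g_{j,n}a_ng_{j,n})\to\tau(g_jag_j).
\]
If $h_n=1$ for all $n$, then $h=1$ and the embeddings can be chosen unital.
\end{theorem}

\begin{proof}
Fix a free ultrafilter $\U$. Let $\mathscr{S}$ be the set of sequences $(a_n)$, with $a_n\in\A_n$, for which
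\[
\sup_n\big(\|a_n\|+\|a_n\|_1+\Lip(a_n)+\rad(a_n)+\rad(a_n^\ast)\big)<\infty .
\]
By \eqref{rad-eq} and Theorem (\ref{lip-thm}), $\mathscr{S}$ is a *-algebra. It is stable under $P$, and its self-adjoint part is stable under smooth functions which vanish at $0$. Let $\A_\circ$ be its image in the norm ultraproduct $\B=\prod_\U\A_n$, and let $\A$ be the closure of $\A_\circ$. Let $h,g_j\in\A_\circ$ be the classes of $(h_n)$ and $(g_{j,n})_n$. By \eqref{unit-eq}, $(g_j)$ is an approximate unit of $\A$. By Corollary (\ref{covering-cor}), $g_j\A_\circ g_j$ is a countable union of totally bounded sets. So $\A$ is separable.

\begin{step}We construct $(\vN,\tau)$.\end{step}

For $a,b\in\A_\circ$, with representatives in $\mathscr{S}$, set $\langle a,b\rangle=\lim_\U\tau^n(a_n^\ast b_n)$. This does not depend on the representatives, because $\|x\|_2^2\leq\|x\|\|x\|_1$. It is positive definite by Lemma (\ref{norms-lemma}). We have $\langle a,b\rangle=\langle b^\ast,a^\ast\rangle$, $\langle ab,c\rangle=\langle b,a^\ast c\rangle$ and $\|ab\|_2\leq\|a\|\|b\|_2$, and also $\|g_jag_j-a\|_2\to0$. So $\A_\circ$ is a Hilbert algebra. Its completion is separable, since $\|g_jag_j\|_2\leq\|a\|\|g_j\|_2$.

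Let $\vN$ be its left von Neumann algebra, with its canonical trace $\tau$. Thus $\tau(a^\ast b)=\langle a,b\rangle$, and $L^2(\vN)$ is the closure of $\A_\circ$ in the Hilbert space ultraproduct $\prod_\U L^2(\vN_n)$. We will use the Kaplansky density theorem for Hilbert algebras \cite[Theorem VI.1.26]{Takesaki}:
\begin{equation}\label{kaplansky-eq}
\text{each }x\in\vN\cap L^2\text{ is an }L^2\text{-limit of elements of }\A_\circ\text{ of norm at most }\|x\|.
\end{equation}

The representation $\A\to\vN$ is faithful. Otherwise, its kernel contains a positive $a$ of norm $1$. Take a self-adjoint $b\in\A_\circ$ with $\|a-b\|<\frac14$, and a smooth function $f$ equal to $0$ on $[-\frac14,\frac14]$ and to $1$ on $[\frac34,\frac54]$. Then $x=f(b)$ is a nonzero element of $\A_\circ$ in the kernel. This is absurd, since $x$ maps the vector $x^\ast$ to $xx^\ast\neq0$.

For $a,x\in\A_\circ$ we have $|\tau(ax)|\leq\|x\|\lim_\U\|a_n\|_1$. By \eqref{kaplansky-eq}, $\A_\circ\subseteq L^1(\vN)$. It is dense there, because it is an algebra which is dense in $L^2(\vN)$.

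\begin{step}We construct the semigroup.\end{step}

The maps $P_t$ act entrywise on $\A$ as completely positive contractions. By Theorem (\ref{lip-thm}), $P_ta\to a$ in norm as $t\to0$. On $\A_\circ$ they are symmetric contractions for $\|\cdot\|_2$, and they extend to a strongly continuous self-adjoint semigroup on $L^2(\vN)$. By symmetry and the Kaplansky density theorem, they are also contractions for the norm of $L^1(\vN)$. Their adjoints are normal maps of $\vN$ which extend $P_t$, and which agree with the $L^2$ semigroup on $\vN\cap L^2$. They are completely positive by density. They are unital, because $g_j\to1$ strongly and $\|P_tg_j-g_j\|\leq\omega(t)/j$. Let $\E$ be the form of this semigroup.

\begin{step}We construct the first order calculus.\end{step}

Let $\mathscr{T}$ be the set of $(a_n)\in\mathscr{S}$ with $a_n\in\dom\Delta$ and $\sup_n\|\Delta a_n\|_2<\infty$. Let $\A_\Delta$ be its image in $\A_\circ$. In each $\vN_n$, Theorem (\ref{lip-thm}) gives
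\begin{equation}\label{bounded-vector-eq}
\max\{\|(\partial b)x\|,\|x\,\partial b\|\}\leq\Lip(b)\|x\|_2\qquad(b\in\DA).
\end{equation}
So \eqref{polar-eq} shows that, for Lipschitz $a,b\in\dom\Delta$, we have $a^\ast b\in\dom\Delta$ and
\[
\|\Delta(a^\ast b)\|_2\leq\|\Delta a\|_2\|b\|+\|a\|\|\Delta b\|_2+2\E(a)^{1/2}\Lip(b).
\]
Hence $\mathscr{T}$ is a *-algebra. It contains $P_t\mathscr{S}$ for $t>0$. Since $P_t$ is bounded from $L^2$ to $\dom\E$, the algebra $\A_\Delta$ is a core for $\E$. By \eqref{kaplansky-eq}, each $a\in\vN\cap\dom\E$ is moreover the limit in the form norm of a norm bounded sequence in $\A_\Delta$.

By the spectral theorem, $|\E(a_n)-t^{-1}\langle a_n,a_n-P_ta_n\rangle|\leq\frac t2\|\Delta a_n\|_2^2$. Therefore
\begin{equation}\label{energy-eq}
\E(a)=\lim_\U\E(a_n)\quad\text{for all }(a_n)\in\mathscr{T}\text{ with class }a .
\end{equation}
The Hilbert space ultraproduct $\prod_\U\Hil_n$ is a $\B$-bimodule with an involution $J$. By \eqref{energy-eq}, $\partial a\coloneqq(\partial a_n)$ is well defined on $\A_\Delta$ and $\|\partial a\|^2=\E(a)$. It satisfies the Leibniz rule and $\partial(a^\ast)=J\partial a$. Let $\Hil$ be the closed span of the vectors $(\partial a)x$, for $a\in\A_\Delta$ and $x\in\A_\circ$. By the Leibniz rule, $\Hil$ is an $\A$-bimodule.

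We check that no energy is lost at infinity, that is, $\partial a\in\Hil$ for $a\in\A_\Delta$. The positive contractions $f_j=P_1g_j\in\A_\Delta$ form an approximate unit of $\A$, and $\|a\,\partial f_j\|\leq e^{-K}\|a\|_2/j$ by \eqref{bounded-vector-eq}. Since $\E$ is lower semicontinuous,
\[
\|\partial a\|^2\leq\liminf_j\E(af_j)=\liminf_j\|(\partial a)f_j\|^2 .
\]
As $\|(\partial a)(1-f_j)\|^2\leq\|\partial a\|^2-\|(\partial a)f_j\|^2$, we get $(\partial a)f_j\to\partial a$. So $\partial a\in\Hil$, and consequently $J\Hil=\Hil$.

By \eqref{bounded-vector-eq}, each map $x\mapsto(\partial a)x$ extends to a bounded right $\A$-module map from $L^2(\vN)$ to $\Hil$. By polar decomposition, the closure of its range is isomorphic to a right submodule of $L^2(\vN)$. These ranges span a dense subspace of $\Hil$. So the right action of $\A$ extends to a normal unital action of $\vN$. Using $J$, so does the left action. Finally, extend $\partial$ to $\dom\E$ by continuity. The Leibniz rule passes from $\A_\Delta$ to $\vN\cap\dom\E$ by the bounded approximation above. Thus $(\vN,\tau,P)$ is a quantum Dirichlet space.

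\begin{step}We prove that $(\vN,\tau,P)$ is a $\CGE(K,N)$ space.\end{step}

Let $a\in\Mat_k(\A_\Delta)$, and let $\rho=bb^\ast$ with $b\in\Mat_k(\A_\circ)$ and $\|b\|_2=1$. Represent $a$ over $\mathscr{T}$, and $b$ over $\mathscr{S}$ with $\|b_n\|_2=1$ for $\U$-almost all $n$. Then \eqref{CGE-eq} holds for $a_n$ and $\rho_n=b_nb_n^\ast$. Since $\Lambda$ is a uniform limit of polynomials on bounded sets, the two weighted norms converge along $\U$ to $\|\partial P_ta\|_\rho$ and $\|\partial a\|_{P_t\rho}$. By \eqref{energy-eq}, $\E(a_n,P_t\rho_n)$ converges along $\U$ to $\E(a,P_t\rho)$. So \eqref{CGE-eq} holds for $a$ and $\rho$. The general case follows from Remark (\ref{closure-rmk}), on applying \eqref{kaplansky-eq} to the entries of $\rho^{1/2}$.

In particular, Theorem (\ref{lip-thm}) applies to $\vN$. If $y\in\Mat_k(\A)$ is represented by $(y_n)$, then $\sigma_t(y)=\lim_\U\sigma_t(y_n)$, and therefore
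\begin{equation}\label{recovery-eq}
\Lip(y)\leq\lim_\U\Lip(y_n)\qquad\text{and}\qquad\lim_\U\Lip(P_ty_n)\leq\frac{\sigma_t(y)}{\sqrt{\beta(t)}}\leq e^{-Kt}\Lip(y).
\end{equation}

\begin{step}We prove that the limit is $D$-pinned, with C*-algebra $\A$.\end{step}

The functional $\lim_\U\mu^n$ is a state of $\A$ with value $1$ at $h$. Extend it to a state $\mu$ of $\vN$.

We first show that $g_jyg_j\in\A$ for each Lipschitz $y\in\vN$. Take a bounded sequence $(y^i)$ in $\A_\circ$ converging strongly to $y$, and fix $t>0$. Then $P_t(g_jy^ig_j)\to P_t(g_jyg_j)$ in $L^2$. The elements $P_t(g_jy^ig_j)$ have representatives in $\mathscr{S}$ whose norms, seminorms and radii are bounded independently of $i$. By Lemma (\ref{norms-lemma}), applied in each $\vN_n$, they form a Cauchy sequence in $\A$. So $P_t(g_jyg_j)\in\A$. As $g_jyg_j$ is Lipschitz, it is the norm limit of these elements as $t\to0$.

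Next, let $x\in\A_\circ$ be represented by $(x_n)\in\mathscr{S}$, and let $R=\lim_\U\rad(x_n)$. For Lipschitz $y\in\Mat_k(\A)$, apply the definition of $\rad(x_n)$ to $P_ty_n$, use \eqref{recovery-eq}, and let $t\to0$. This gives $\|(y-\mu_k(y))x\|\leq R\,\Lip(y)$. For Lipschitz $y\in\Mat_k(\vN)$, apply this inequality to $g_jyg_j$. As $j\to\infty$, these elements converge strongly to $y$, with $\mu_k(g_jyg_j)\to\mu_k(y)$ because $\mu(g_j)\to1$, and with $\Lip(g_jyg_j)\leq\Lip(y)+2\|y\|/j$. Hence
\[
\rad(x)\leq\lim_\U\rad(x_n).
\]
For $x=1-(1-h)^m$, which converges strongly to $\supp h$, this gives $\rad(\supp h)\leq D$. If $\Lip(y)=0$, it gives $(y-\mu(y))\A_\circ=0$, so $y$ is a scalar. We have $\Lip(h)\leq1$ by \eqref{recovery-eq}. By \eqref{unit-eq}, $|\tau^n(h_ng_{j,n})-1|\leq(1+D)/j$, so $\tau(h)=\lim_j\tau(hg_j)=1$. Thus the limit is $D$-pinned.

Its C*-algebra contains $\A_\circ$. Conversely, if $\Lip(a)$, $\rad(a)$ and $\rad(a^\ast)$ are finite, then $g_jag_j\in\A$ converges to $a$ by \eqref{absorb-eq}. So this C*-algebra is $\A$.

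\begin{step}We extract a convergent subsequence.\end{step}

By Corollary (\ref{covering-cor}), for all positive integers $j,M,m$, the set $g_{j,n}B_M(\A_n)g_{j,n}$ has a $\frac1m$-dense subset whose cardinality is bounded independently of $n$. Arrange these points into finitely many sequences in $\mathscr{S}$, which we call net sequences. Let $\mathscr{S}_0\subseteq\mathscr{S}$ be a countable *-algebra over $\mathbb{Q}[i]$ with dense image in $\A$, stable under $P_t$ for rational $t$, and containing $(h_n)$, all $(g_{j,n})_n$ and all net sequences. By a diagonal argument, pass to a subsequence along which
\[
\|a_n+\lambda\|,\qquad\mu^n(a_n),\qquad\tau^n(a_n^\ast b_n)\qquad(a,b\in\mathscr{S}_0,\ \lambda\in\mathbb{Q}[i])
\]
converge to their limits along $\U$. Here the norm is that of the algebra $\A_n^+$ obtained by adjoining a unit.

The C*-algebra generated by $1$, $\mathscr{S}_0$ and $\bigoplus_n\A_n^+$ is then a separable unital continuous field over $X=\N\cup\{\infty\}$, with fibers $\A_n^+$ and $\A^+$. These fibers are nuclear by Theorem (\ref{nuclear-thm}). By Blanchard's theorem \cite[Theorem 3.2]{Blanchard}, such a field has a unital $C(X)$-linear embedding in $C(X)\otimes\mathcal{O}_2$ with a $C(X)$-linear completely positive left inverse. So each fiber embeds in $\mathcal{O}_2$, and every sequence in $\mathscr{S}_0$ converges in $\mathcal{O}_2$ to its class in $\A$. If all $h_n=1$, then $h$ is the unit of $\A$, no unit needs to be adjoined, and the embeddings are unital.

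The convergence of the pins, traces and semigroups holds on $\mathscr{S}_0$; for irrational $t$, use Theorem (\ref{lip-thm})(4). By density it holds for every convergent sequence $a_n\to a$. In particular, $\sigma_t(a_n)\to\sigma_t(a)$. As in \eqref{recovery-eq}, we get $\Lip(a)\leq\liminf\Lip(a_n)$ and $\limsup\Lip(P_ta_n)\leq e^{-Kt}\Lip(a)$. The first inequality gives Condition (2) of Definition (\ref{local-def}). The second gives Condition (1), with the sequence $P_{t_n}a_n$, where $t_n\to0$ slowly enough.

It suffices to check Condition (3) for $x=g_j$. By Condition (1), after taking real parts and rescaling, each element of $B_M(\A)$ is a limit of elements of $B_M(\A_n)$. Since $g_jB_M(\A)g_j$ is totally bounded, this gives one half of the Hausdorff estimate. For the other half, it is enough to show that the class $z$ of a net sequence $(g_{j,n}a_ng_{j,n})$, with $a_n\in B_M(\A_n)$, lies in the closure of $g_jB_M(\A)g_j$. Let $b_i\in\A_\circ$ be the class of $(g_{i,n}a_ng_{i,n})$. By \eqref{recovery-eq}, $(1+2M/i)^{-1}b_i\in B_M(\A)$. Since $g_ig_j\to g_j$ as $i\to\infty$, we have $g_jb_ig_j\to z$. This completes the proof.
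\end{proof}

\section{The Quantum Compact Case}

\begin{definition}
A $\CGE(K,N)$ space has \emph{radius at most $D$} when $\tau(1)=1$ and $\|y-(\tau\otimes\id)(y)\|\leq D\,\Lip(y)$ for all $k\geq1$ and all Lipschitz $y\in\Mat_k(\vN)$.
\end{definition}

Such a space is $D$-pinned, with $\mu=\tau$ and $h=1$, and we may take $g_j=1$. Its C*-algebra $\A$ is the closure of the Lipschitz elements. By Corollary (\ref{covering-cor}), the set $\{a=a^\ast:\Lip(a)\leq1,\ \tau(a)=0\}$ is compact. So $(\A,\Lip)$ is a Leibniz quantum compact metric space \cite{Rieffel98,Lat15}.

\subsection{The Spectrum}

The next result completes the proof of Theorem (\ref{thm-C}). By Weyl's law for manifolds, the threshold $N$ cannot be lowered when $N$ is an integer.

\begin{theorem}\label{weyl-thm}
For $p>N$ there is $C$ such that, in every $\CGE(K,N)$ space of radius at most $D$ and for all $\lambda\geq1$, the spectral subspace of $\Delta$ for $[0,\lambda]$ has dimension at most $C\lambda^{p/2}$.
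\end{theorem}

\begin{proof}
Define $\eta\in(0,1)$ by $1-(4+D)\eta=N/p$, and let $t=\eta/\lambda$. Let $\xi_1,\dots,\xi_k$ be orthonormal vectors in the spectral subspace. Set $v=k^{-1/2}\sum_i\xi_i\otimes e_{i1}$ and $\rho=vv^\ast$. Then $\rho$ is a density of $\Mat_k(\vN)$ with $(\tau\otimes\id)(\rho)=1/k$. Let $F$ be as in Lemma (\ref{entropy-lemma}).

The left support of the column $P_tv$ has trace at most $1$, and $P_t\rho\geq(P_tv)(P_tv)^\ast$. Testing \eqref{excess-eq} on this projection gives
\[
F_t(s)\geq\|P_tv\|_2^2-s\geq1-2\eta-s .
\]
On the other hand, $e=1_{(s,\infty)}(P_1\rho)$ has trace at most $1/s$. By Theorem (\ref{doubling-thm}), there is a positive $u\geq P_1e-\eta$ with $\Lip(u)\leq\eta$ and $\tau_k(u)\leq C'/s$, where $C'$ depends on $\eta$. Since $u\leq(\tau\otimes\id)(u)+D\eta$,
\[
F_1(s)\leq\tau_k(\rho P_1e)\leq\frac{\tau_k(u)}{k}+(1+D)\eta\leq(2+D)\eta\qquad\text{for }s\geq s_0\coloneqq\frac{C'}{\eta k}.
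\]
If $s_0\geq1$, then $k\leq C'/\eta$. Otherwise, we integrate over $[s_0,1]$ and Lemma (\ref{entropy-lemma}) gives
\[
\frac Np\log\frac{\eta k}{C'}-1\leq\frac N2\log\frac\lambda\eta+c_0 .
\]
In both cases, $k\leq C\lambda^{p/2}$.
\end{proof}

\subsection{Convergence for the Propinquity}

A \emph{tunnel} between two Leibniz quantum compact metric spaces is a third such space with a unital *-epimorphism onto each, such that the two given seminorms are the quotient seminorms on self-adjoint elements. Its \emph{extent} is the larger of the Hausdorff distances from its state space to the two embedded state spaces. The \emph{propinquity} is the infimum of the extents \cite{Lat15,Lat17a}. For the \emph{pointed propinquity}, one also takes into account the distance in the tunnel between two given base states. By \cite[Section 5.1]{Lat25}, convergence for the pointed propinquity implies convergence for the metametric, with the trivial topographies.

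We write $\lambda_1\leq\lambda_2\leq\cdots$ for the eigenvalues of $\Delta$ with multiplicity, with $\lambda_k=\infty$ if $k>\dim\vN$.

\begin{theorem}\label{compact-thm}
Let $(\vN_n,\tau^n,P)_{n\in\N}$ be $\CGE(K,N)$ spaces of radius at most $D$. Then the limit in Theorem (\ref{main-thm}) has radius at most $D$. The subsequence can be chosen so that $(\A_n,\Lip,\tau^n)$ converges to $(\A,\Lip,\tau)$ for the pointed propinquity, and $\lambda_k(\vN_n)\to\lambda_k(\vN)$ in $[0,\infty]$ for every $k$.
\end{theorem}

\begin{proof}
In the limit, $h=1$ and $\mu=\tau$ on $\A$, so the radius is at most $D$. The embeddings in $\mathcal{O}_2$ are unital. Fix an integer $M\geq D$, and choose $\varepsilon_n\to0$ with $\varepsilon_n>\Haus(B_M(\A_n),B_M(\A))$. On $\A_n\oplus\A$, set
\[
\mathsf{T}_n(a,b)=\max\left\{\Lip(a),\ \Lip(b),\ \frac{\|a-b\|}{\varepsilon_n}\right\}.
\]
This seminorm is Leibniz and lower semicontinuous, and its unit ball is compact modulo scalars. In both algebras, every self-adjoint element of seminorm at most $1$ lies in $B_M+\R1$. So the quotient seminorms of $\mathsf{T}_n$ are the given ones, and we have a tunnel. A state of either algebra extends to $\mathcal{O}_2$, and then restricts to a state of the other at distance at most $\varepsilon_n$. By convexity, the extent is at most $\varepsilon_n$. The distance between the traces is at most
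\[
\sup\{|\tau^n(a)-\tau(b)|:a\in\A_n,\ b\in B_M(\A),\ \|a-b\|\leq\varepsilon_n\}.
\]
This tends to $0$, by Condition (2) of Definition (\ref{local-def}) and the compactness of $B_M(\A)$.

We turn to the eigenvalues. Let $T$ be the ultraproduct of the operators $P_1$, acting on $\prod_\U L^2(\vN_n)$. We show that its range lies in $L^2(\vN)$. Let $\|x_n\|_2\leq1$, let $m\geq1$, and set $q_n=1_{(m,\infty)}(|x_n|)$. Then $\tau^n(q_n)\leq m^{-2}$, and the sequence $P_1(x_n(1-q_n))$ belongs to $\mathscr{S}$. By complete positivity, $P_1(x_nq_n)P_1(x_nq_n)^\ast\leq\|P_1q_n\|\,P_1(x_nx_n^\ast)$, and so
\[
\|P_1(x_nq_n)\|_2^2\leq\|P_1q_n\| .
\]
By Lemma (\ref{norms-lemma}), the right hand side tends to $0$ as $m\to\infty$, uniformly in $n$. So the range of $T$ lies in $L^2(\vN)$. Since $T$ is self-adjoint, $T=P_1\oplus0$.

An orthonormal $k$-tuple in the ultraproduct is the class of a sequence of orthonormal $k$-tuples, and conversely. Hence the $k$-th max-min value of $T$ is the limit along $\U$ of the $k$-th max-min values of the factors. All these operators are compact by Theorem (\ref{weyl-thm}), so $e^{-\lambda_k(\vN)}=\lim_\U e^{-\lambda_k(\vN_n)}$. We include these countably many limits in the diagonal argument which selects the subsequence.
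\end{proof}

\subsection{Nonnegative Curvature}

The next result completes the proof of Theorem (\ref{thm-A}). Its hypothesis holds when the state space has diameter at most $D$ for the Monge-Kantorovich metric.

\begin{theorem}
Let $K\geq0$, and consider a $\CGE(K,N)$ space with $\tau(1)=1$. If $\|a-\tau(a)\|\leq D\,\Lip(a)$ for all self-adjoint Lipschitz $a\in\vN$, then the radius is at most $7ND$.
\end{theorem}

\begin{proof}
Since $K\geq0$, we have $\beta(t)\geq2t$ and $\omega(t)\leq\sqrt{2Nt}$. Let $a\in\vN$ be self-adjoint with $\tau(a)=0$. By Theorem (\ref{lip-thm}), $\|P_{2D^2}a\|\leq\|a\|/2$, so $\|P_{2mD^2}a\|_2\leq2^{-m}\|a\|$ for all $m$. By the spectral theorem, $\Delta\geq\gamma\coloneqq\frac{\log2}{2D^2}$ on the orthogonal complement of $1$. In an amplification, the same bound holds on the orthogonal complement of $\Mat_k$.

Let $t=2N/\gamma$, let $\rho$ be a bounded density of $\Mat_k(\vN)$, and let $\nu=P_t\rho$. Since $4\Lambda(x,y)\leq(\sqrt x+\sqrt y)^2$, Expressions \eqref{chain-eq} and \eqref{fisher-eq} give $\E(\sqrt{\nu+\delta}-\sqrt\delta)\leq\frac{N}{8t}$. Letting $\delta\to0$, we get $\E(\sqrt\nu)\leq\gamma/16$. So $c=(\tau\otimes\id)(\sqrt\nu)\in\Mat_k$ satisfies $\|\sqrt\nu-c\|_2\leq\frac14$, and hence $\|\nu-c^2\|_1\leq\frac12$.

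Let $y\in\Mat_k(\vN)$ be self-adjoint with $(\tau\otimes\id)(y)=0$. Then $|\tau_k(\rho P_ty)|=|\tau_k((\nu-c^2)y)|\leq\|y\|/2$ for all $\rho$, so $\|P_ty\|\leq\|y\|/2$. Therefore
\[
\|y\|\leq2\|y-P_ty\|\leq\frac{4N}{\sqrt\gamma}\,\Lip(y)\leq7ND\,\Lip(y).
\]
For general $y$, use $y\otimes e_{12}+y^\ast\otimes e_{21}$.
\end{proof}

\section{Classical and Noncommutative Examples}

We check that our hypotheses cover closed Riemannian manifolds and several standard families of quantum metric spaces. The computation is of the type used in \cite{CM,WZ}. Further examples on matrix algebras are given in \cite{WZ}.

Let $X$ be a closed connected Riemannian manifold with normalized volume, and let $G$ be a compact group of isometries of $X$. Let $G$ act ergodically on a von Neumann algebra $\B$ with separable predual. By \cite{HLS,Connes76}, the invariant state $\mathrm{tr}$ of $\B$ is a trace and $\B$ is hyperfinite. The heat semigroup of $X$ acts on $L^\infty(X)\bar\otimes\B$ and preserves the fixed point algebra of the diagonal action.

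\begin{theorem}\label{example-thm}
If $\dim X\leq N$ and $\mathrm{Ric}\geq K$, then $(L^\infty(X)\bar\otimes\B)^G$ is a $\CGE(K,N)$ space of radius at most $\mathrm{diam}(X)$.
\end{theorem}

\begin{proof}
The calculus is the differential, with values in the square integrable $L^2(\B)$-valued $1$-forms. It suffices to prove \eqref{CGE-eq} on $L^\infty(X)\bar\otimes\Mat_k(\B)$. By Remark (\ref{closure-rmk}), we may replace $\Mat_k(\B)$ with a finite dimensional algebra, and assume that $a$ and $\rho$ are smooth, with $\rho$ invertible.

For a $1$-form $\xi$ with components $\xi_i$ in an orthonormal frame, let
\[
\Theta(\rho,\xi)=\sum_i\int_0^1\mathrm{tr}(\xi_i^\ast\rho^\theta\xi_i\rho^{1-\theta})\,d\theta .
\]
This is quadratic in $\xi$, and concave in $\rho$ by Lieb's theorem \cite{Lieb}. Set $\rho_s=P_s\rho$, $a_s=P_{t-s}a$, $\xi_s=da_s$ and $f(s)=\int_X\Theta(\rho_s,\xi_s)$. Then $\dot\rho_s=-\Delta\rho_s$ and, by Bochner's formula, $\dot\xi_s=(\nabla^\ast\nabla+\mathrm{Ric})\xi_s$. When we integrate by parts, the mixed second derivatives of $\Theta$ cancel, and we find
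\[
f'(s)\geq2Kf(s)+\int_X\sum_i\Big(2\Theta(\rho_s,\nabla_i\xi_s)-\partial_\rho^2\Theta(\rho_s,\xi_s)[\nabla_i\rho_s,\nabla_i\rho_s]\Big).
\]
By concavity, we may drop the last term. Keeping only the diagonal of the Hessian of $a_s$ and using the Cauchy-Schwarz inequality twice, we obtain
\[
f'(s)-2Kf(s)\geq\frac2N\big\langle\Delta a_s,\Lambda(\mathsf{l}_{\rho_s},\mathsf{r}_{\rho_s})\Delta a_s\big\rangle\geq\frac2N|\langle\Delta a_s,\rho_s\rangle|^2=\frac2N|\E(a,P_t\rho)|^2 .
\]
The second inequality uses $\Lambda(\mathsf{l}_{\rho_s},\mathsf{r}_{\rho_s})1=\rho_s$. Multiplying by $e^{-2Ks}$ and integrating over $[0,t]$ gives \eqref{CGE-eq}.

Let $y$ be a Lipschitz matrix over the fixed point algebra. As the trace is finite, $y\in\dom\E$, and $\Gamma(y)=\sum_i|\nabla_iy|^2\leq\Lip(y)^2$. So $y$ is an $\Lip(y)$-Lipschitz map from $X$ to $\Mat_k(\B)$, and $\|y-\int_Xy\|\leq\mathrm{diam}(X)\Lip(y)$. The mean $\int_Xy$ is $G$-invariant, so by ergodicity it equals $(\tau\otimes\id)(y)$.
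\end{proof}

\begin{example}
For trivial $G$ we obtain the manifold $X$, with its usual Lipschitz seminorm on real functions. So Theorem (\ref{thm-A}) contains Gromov's theorem for closed manifolds. Given $x_0\in X$, let $\mu$ extend the evaluation at $x_0$, let $h=(1-d(x_0,\cdot))_+$, and rescale the volume so that $\int h=1$. Then $X$ is $1$-pinned, whatever its diameter.

When $G$ is a torus and $\B$ a quantum torus, we obtain the deformations of Connes and Landi \cite{CL}. When $X=G$ is a compact connected Lie group with a bi-invariant metric, the fixed point algebra is $\B$ and $\Delta$ is the Casimir operator. So the ergodic actions of such groups, studied in \cite{Rieffel98}, are $\CGE(0,\dim G)$ spaces. They include quantum tori and fuzzy spheres. In Theorem (\ref{thm-A}), the manifold, the group and the action may all vary.
\end{example}

\begin{example}
Let $J_1,J_2,J_3$ generate the spin $j$ representation of $SU(2)$. Give $\Mat_{2j+1}$ the trace $\Tr$ and the Laplacian $\Delta=j^{-1}\sum_i[J_i,[J_i,\cdot]]$, so that $\Gamma(a)=j^{-1}\sum_i|[J_i,a]|^2$. This is the fuzzy sphere, magnified to the scale of its noncommutativity. It is a $\CGE(0,3)$ space by Theorem (\ref{example-thm}). Since $\Gamma(J_3)\leq j+1$, its diameter is at least $2j/\sqrt{j+1}$, which tends to infinity.

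Let $h$ and $\mu$ be the projection and the state given by the highest weight vector. Then $\Gamma(h)$ is the projection on the two highest weight spaces, so $\Lip(h)=1$. The operator $J_+=J_1+iJ_2$ satisfies $J_+h=0$ and $J_+^\ast J_+\geq2j(1-h)$. Hence, for every matrix $y$,
\[
\|(y-\mu_k(y))h\|=\|(1-h)yh\|\leq\frac{\|[J_+,y]h\|}{\sqrt{2j}}\leq\Lip(y).
\]
So these spaces are $1$-pinned for all $j$, and Theorem (\ref{thm-B}) applies to them.
\end{example}

\begin{remark}
The dimension bound is needed, as the round unit spheres of growing dimension show. Its entropic form is needed too. On $\C^m$ with the uniform measure, let $\Delta f=f-\tau(f)$. Then $2\Gamma(f)=|\Delta f|^2+\tau(|\Delta f|^2)$, and the iterated carr\'e du champ satisfies $\Gamma_2(f)\geq\frac12\Gamma(f)\geq\frac14|\Delta f|^2$. So the Bakry-\'Emery condition with curvature $0$ and dimension $4$ holds for all $m$, and the diameter is at most $2\sqrt2$. Yet the $m$ points are at mutual distance at least $1$, so no subsequence converges.
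\end{remark}

\end{document}
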